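# Perfectly Secure Oblivious RAM from Sampling Correctors

Claude

*Autonomous unpublished manuscript*

## Abstract

An oblivious RAM (ORAM) simulates a memory of $N$ words while hiding which words are requested. It is *perfectly secure* if the distribution of its access pattern is exactly the same for all request sequences of a given length. With logarithmic word size and a constant number of private registers, statistical security is achievable with overhead $O(\log^2 N)$. For perfect security, the best bound known to us is $O(\log^3 N/\log\log N)$.

We construct a perfectly secure ORAM with expected amortized overhead $O(\log^2 N\,(\log\log N)^2)$. This closes the gap between the two bounds up to the $(\log\log N)^2$ factor.

Our first ingredient is a sampling corrector, in the spirit of Canonne, Gouleakis and Rubinfeld. Fresh random addresses have almost the right distribution to serve as dummy lookups, and we correct them on the fly to have exactly the right one. The second is a way of updating all pointers after a reshuffle by sending only $O(\log\log N)$ bits for most items.

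## 1 Introduction

The addresses that a program touches can give away what it computes, even when its data are hidden. A storage provider sees which encrypted records are fetched. A process that shares a cache sees which lines are evicted. Parties running a secure computation must open an index before they can use it. Goldreich and Ostrovsky [GO96] introduced oblivious RAM as a general remedy: each request is replaced by several probes whose locations reveal nothing.

The price depends on what "nothing" means. Against computationally bounded observers, the optimal overhead is $\Theta(\log N)$ [LN18, AKL+20]. Against unbounded observers, $O(\log^2 N)$ suffices if an inverse-polynomial error is tolerated [WCS15]. With no error at all, the overhead has stayed close to $\log^3 N$ since the first construction [DMN11]. Subsequent work [CNS18, CSLN21] saved a factor of $\log\log N$ and left open whether perfect security can approach the statistical bound.

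In this work we show that it can. One of our components resembles the *sampling correctors* of Canonne, Gouleakis and Rubinfeld [CGR18]. A corrector receives samples from a distribution that nearly has some property, and emits samples from a nearby distribution that has it exactly. Their key observation is that this can be much cheaper than learning the distribution first. The same saving is available inside an ORAM, where "learning" means obliviously tabulating a list of random addresses and costs a logarithmic factor.

### 1.1 Our model

A client with $O(1)$ private registers works on a memory of $\Theta(\log N)$-bit words. An observer sees which locations are probed but, as usual, not their contents. The client must answer read and write requests online and without error. There are no computational assumptions and no random oracle. The *overhead* is the number of steps per request. Formal definitions are in Section 3.

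### 1.2 Our results

**Theorem 1.1.** *There is a perfectly secure ORAM that serves any $T\ge N$ requests in*
$$O\big(T\log^2 N\,(\log\log N)^2\big)$$
*expected steps. It uses $O(1)$ private registers and $N\log^{O(1)}N$ words of memory.*

As in [CNS18], we keep $\log N$ hierarchies of $O(\log N)$ randomly permuted tables, and each hierarchy stores pointers into the next. Earlier constructions sort whenever they rebuild a table, which accounts for the third logarithm. It is known how to *reshuffle* without sorting [PPRY18, AKL+20]. Sorting has two further uses, and we remove both.

**Correcting dummy lookups.** Most lookups in a table are dummies, and they must be distributed exactly like real ones. Independent uniform addresses will not do, because real items compete for space and so their addresses are slightly dependent. Sections 4 and 5 correct this discrepancy. The corrector keeps only coarse counts and makes its choices at lookup time. A small precomputed reserve covers the rare moments when the dependence matters. Nobody can see when the reserve is in use, and it can never run out.

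**Correcting pointers instead of recomputing them.** After a reshuffle, every pointer to a moved item is stale. In Section 6 we reshuffle so that almost every new position is determined by the old one and $O(\log\log N)$ further bits. We deliver these bits by replaying the recorded history of all moves. Since the $\log N$ hierarchies have the same shape, one word operation replays a move in all of them.

### 1.3 Open problems

**The remaining factor.** We do not reach $O(\log^2 N)$ exactly. One factor of $\log\log N$ comes from the slack in our tables, and the other from the length of the pointer corrections. Can they be removed?

**Worst-case cost and space.** Our bound is amortized and expected, and our space is superlinear, whereas [CNS18, CSLN21] use linear space. We also make no attempt to control constants.

### 1.4 Previous work

Damgård, Meldgaard and Nielsen [DMN11] gave the first perfectly secure ORAM with polylogarithmic overhead, namely $O(\log^3 N)$. Chan, Nayak and Shi [CNS18] obtained the same overhead with linear space and in the parallel setting. Chan, Shi, Lin and Nayak [CSLN21] improved it to $O(\log^3N/\log\log N)$. To our knowledge this was the best bound in our model. These bounds are amortized and expected, like ours.

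We use several ideas from this literature.

- The hierarchy of tables comes from [GO96], and recursive position maps from [SCSL11]. Their combination, with all hierarchies rebuilt together, is from [CNS18].
- Reusing the residual randomness of untouched items is due to [PPRY18]. Merging by first sampling *which cells* each source will occupy is the Intersperse procedure of [AKL+20]. That paper also uses expanders, reversed routing and word-level parallelism.
- The leaves of our tables resemble the buckets of Ring ORAM [RFK+15].

From [CGR18] we take the notion of a sampling corrector. Their monotonicity corrector with cumulative queries learns only coarse weights, postpones local corrections until sampling time, sets aside a budget for them, and restarts by rejection. Section 4 has a similar structure, with the additional requirement that the corrector's own memory accesses leak nothing.

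## 2 Preliminaries

Throughout, $N$ is a sufficiently large power of two, $D=\log_2N$, and $\lambda=\lceil\log_2D\rceil$. Words have $\Theta(D)$ bits, and at least $D$. A *cell* holds a record of $O(1)$ words or is empty.

**Oblivious procedures.** A procedure is *oblivious* if its probes depend only on public sizes. Branching on a hidden bit is always implemented by making the probes of both branches. A *conditional swap* reads two publicly known cells and writes them back, exchanged or not according to a hidden bit. A sequence of such swaps can be undone by storing the bits and running it backwards.

**Fact 2.1** (Sorting [AKS83, Goo14]). *One can sort $n$ records obliviously, by conditional swaps, in $O(n\log n)$ steps.*

**Fact 2.2** (Compaction [AKL+20]). *Given $n$ cells, some of them marked, a deterministic oblivious procedure moves the marked records to the front in $O(n)$ steps. It treats records as opaque objects, and its moves depend only on the marks.*

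We regard these moves as $O(n)$ conditional swaps, on the array and on scratch cells.

**Expanders.** For every $q$, the Gabber–Galil graph on $\mathbb Z_q^2$ is given by eight explicit affine permutations. Its nontrivial normalized eigenvalues are at most $5\sqrt2/8$ in absolute value [GG81; HLW06, Theorem 8.2]. Taking all products of a suitable length $O(\lambda)$ gives the following.

**Fact 2.3.** *There is $\Delta=D^{O(1)}$ such that, for every power of four $B\le N^{O(1)}$, there are permutations $\sigma_0,\dots,\sigma_{\Delta-1}$ of $[B]$ with the following properties. Each of them, and its inverse, can be evaluated in $O(\lambda)$ steps. The operator $(Mx)_v=\frac1\Delta\sum_e x_{\sigma_e^{-1}(v)}$ satisfies $\|Mx\|_2\le\|x\|_2/D$ whenever $\sum_vx_v=0$.*

**Tools from probability.** We use the Chernoff bound in this form: a binomial variable of mean at most $\mu$ exceeds $\mu+u$ with probability at most $e^{-u^2/(3\mu)}$, for $0\le u\le\mu$.

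We also need to sample a histogram without sampling the list it describes. The proof is in Appendix A.

**Lemma 2.4.** *Let $A$ be a power of two, let $n$ be public, and let $k\le n$ be hidden. The histogram of $k$ independent uniform elements of $[A]$ can be sampled exactly and obliviously in $O\big(\lambda(A^3+(n\log A)/D)\big)$ steps.*

## 3 Our model: definitions

In one *step*, the client performs an arithmetic, Boolean or shift operation on its registers, may draw a uniformly random word, and probes one memory location. The *trace* lists the probes, without their contents, and marks the end of each request.

**Definition 3.1** (Perfect ORAM). A *perfectly secure ORAM* is an online algorithm that serves reads and writes to an initially zero array of $N$ words, such that

1. with probability one, all requests are answered correctly;
2. any two request sequences of the same length induce the same distribution on traces.

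**Remark 3.2** (On adaptivity). The definition also covers an observer who chooses each request after seeing the trace so far. Once the observer's coins are fixed, a trace determines the requests, and its probability is the same as if those requests had been fixed in advance.

Our building blocks store items that are each retrieved at most once.

**Definition 3.3** (Schedule). A *schedule* for a set of items is a sequence of lookups. Each lookup is either a *dummy*, or is *real* and names an item. No item is named twice.

A real lookup comes with the current position of its item. A building block may publicly *abort*, in which case the ORAM restarts. Aborts are part of the trace, so their distribution too must be exactly independent of the requests.

## 4 A warmup: correcting one level of hashing

We begin with a single level. There are $k\le K$ items, where $k$ is hidden. Each item receives a label in $[A]$, and no label may be used more than $K'$ times. A real lookup publicly outputs the label of its item. What should a dummy output? A fresh uniform label is not exactly right: $K'+1$ dummies could then all agree, and $K'+1$ real lookups could not.

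Fix a power of two $s$ with $D^4<s\le2N$, and a multiple $K\le N^{O(1)}$ of $s$. Let $A$ be the largest power of four with $A^8\le s$, and let $\ell$ be the least power of two with $\ell\ge\sqrt s$. Put
$$s'=\frac sA,\qquad J=\frac{2s}{\ell},\qquad K'=\frac KA+4s',\qquad C_j=K'-\frac{j\,s'}{J}\quad(0\le j\le J).$$
We allow up to $2s$ lookups, grouped into *phases* $1,\dots,J$ of $\ell$ lookups each.

### 4.1 The target distribution

The **ideal splitter** draws independent uniform labels $X_1,\dots,X_K$ and $Y_1,\dots,Y_{2s}$ from $[A]$. Let $H^j$ be the histogram of $X_1,\dots,X_K,Y_1,\dots,Y_{j\ell}$, and let
$$E_j=\{\max H^j\le C_j\}.$$
The splitter behaves as follows.

- It aborts at the outset if $E_0$ fails. Otherwise item $a$ gets label $X_a$.
- Just before the first lookup of phase $j$, it aborts if $E_j$ fails.
- The $i$-th lookup outputs $X_a$ if it names item $a$, and $Y_i$ if it is a dummy.

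Its *view* consists of the outputs and the moment of the abort, if there is one. Note that $E_0$ enforces the capacity $K'$.

**Lemma 4.1.** *The distribution of the view depends on the schedule only through its length, and does not depend on $k$. The probability of an abort is at most $A\exp(-s'^2/(3K'))$.*

*Proof.* The histograms increase and the thresholds decrease, so $E_0\supseteq E_1\supseteq\dots\supseteq E_J$. Hence passing all tests up to phase $j$ is the single event $E_j$. This event is symmetric in the variables $X_1,\dots,X_K,Y_1,\dots,Y_{j\ell}$.

For $i\le j\ell$, the first $i$ lookups refer to $i$ distinct variables from this list. Therefore
$$p_j(b_1,\dots,b_i)=\Pr[E_j\text{ holds and these variables equal }b_1,\dots,b_i]$$
depends neither on the schedule nor on $k$.

Every view has a probability expressible in these terms. A view that ends in phase $j$ without an abort has probability $p_j(b_1,\dots,b_i)$. A view that aborts on entering phase $j+1$ has probability $p_j(b_1,\dots,b_{j\ell})-p_{j+1}(b_1,\dots,b_{j\ell})$. An initial abort has probability $1-\Pr[E_0]$.

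Finally, an abort implies that $E_J$ fails. Each entry of $H^J$ has mean $K/A+2s'=C_J-s'\le K'$, so the bound follows from the Chernoff and union bounds. ∎

### 4.2 Correcting while sampling

The obvious implementation draws all the $Y_i$ in advance and computes their histograms by oblivious sorting. This is the "learning approach", and it costs a logarithmic factor per lookup. The corrector below tabulates only $O(A\ell)$ labels.

> **The corrector.** The input is the histogram $H^0$. Real lookups supply their labels.
>
> *Preprocessing.* Set $H=H^0$, and abort if $\max H>C_0$. Draw $R=2A+1$ *reserve lists*, each of $\ell$ independent uniform labels, and compute their histograms.
>
> *Start of phase $j$.* Call the phase *safe* if $\max H+\ell\le C_j$. This bit is kept hidden. If the phase is unsafe, add the histogram of list $j\bmod R$ to $H$, and abort if now $\max H>C_j$.
>
> *The $i$-th lookup of the phase.* A real lookup outputs its label. In an unsafe phase, a dummy outputs entry $i$ of list $j\bmod R$. In a safe phase, a dummy outputs a fresh uniform label $b$ and increments $H_b$.
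>
> *End of the phase.* If the phase was safe and had $r$ real lookups, add to $H$ the histogram of $r$ fresh uniform labels, drawn by Lemma 2.4.

The decreasing thresholds ensure that the reserve is large enough in every execution.

**Claim 4.2.** *No reserve list is used in two unsafe phases.*

*Proof.* Let $j$ be the first unsafe phase, so that $\max H>C_j-\ell$ at its start. Since $2As'/J=\ell$, the threshold of phase $j+2A$, if that phase exists, is $C_j-\ell$. As $H$ never decreases, that phase is unsafe and aborts if it is reached. All unsafe phases therefore lie in $\{j,\dots,j+2A\}$, and these numbers are distinct modulo $R$. ∎

**Lemma 4.3.** *For every schedule and every value of $X_1,\dots,X_K$, the corrector and the ideal splitter have the same distribution of views. The corrector takes $O(\lambda s)$ steps in total, and its probes are determined by its view.*

*Proof.* We may complete the last phase with dummies. Define labels $Y_i$ from a run of the corrector, phase by phase.

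- In an unsafe phase, they are the entries of the reserve list.
- In a safe phase, the labels at dummy positions are the fresh outputs. The labels at real positions are a uniformly random ordering of the histogram added at the end of the phase.

By induction, $H=H^{j-1}$ at the start of phase $j$. So whether the phase is safe is determined by $X$ and the earlier $Y_i$.

Given these variables, the $\ell$ labels of phase $j$ are independent and uniform. For a safe phase this is immediate. For an unsafe phase it follows from Claim 4.2, since the list in question has so far influenced neither $H$ nor any output.

In a safe phase $E_j$ holds whatever the new labels are, and in an unsafe phase the corrector tests it. So the corrector outputs and aborts exactly as the ideal splitter does on $(X,Y)$.

For the cost, each reserve histogram is computed by scanning all $A$ counters for each label. This takes $O(RA\ell)=O(s)$ steps in total. A phase takes $O(A+\ell+\lambda(A^3+\ell))=O(\lambda\ell)$ steps, because $A^4\le\ell$.

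Every lookup reads its entry of list $j\bmod R$ and rewrites the counter of the label it outputs, whether or not it needs to. All other probes are oblivious, up to an abort. ∎

## 5 From correcting to one-time tables

We now iterate the splitter. For a power of two $m\le 2N$, a *table of size $m$* holds at most $m$ items and serves at most $m$ lookups. A table of size one is a single cell, probed by every lookup. Assume from now on that $m\ge2$.

### 5.1 The ideal table

Let $s_0=m$. While $s_i>D^4$, let $A_i$ be the value of $A$ for $s=s_i$, and put $s_{i+1}=s_i/A_i$. Since $s_i^{1/16}\le A_i\le s_i^{1/8}$, this stops at some index $h=O(\lambda)$, and $s_i\ge D^3$ for $1\le i\le h$.

The table is a tree of height $h$ whose level-$i$ vertices have $A_i$ children. A level-$i$ vertex holds at most $K_i=(4i+1)s_i$ items.

- **Inner vertices.** A level-$i$ vertex runs an independent ideal splitter with $s=s_i$ and $K=K_i$. It passes each item to the child given by the item's label, and each lookup to the child given by the output. The capacities agree, since $K'=K_{i+1}$.
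- **Leaves.** A leaf has $K_h+2s_h$ cells. It orders them uniformly at random by sorting random $5D$-bit keys, and aborts if two keys are equal. Its items occupy the first cells of this order, and the last $2s_h$ cells form its *dummy list*. Its $j$-th lookup reads entry $j$ of that list. A dummy then probes the listed cell. A real lookup probes and empties the cell of its item.
- **Quotas.** A vertex at level $i\ge1$ aborts if it is sent more than $(1+i/h)s_i$ lookups. So no vertex serves more than $2s_i$ lookups.

The vertices are set up in a fixed top-down order. The table has $(4h+3)m=O(\lambda m)$ cells, and the index of an item's cell determines all of its labels. The *view* of the table lists the vertices and cells visited, up to and including the first abort.

**Lemma 5.1.** *For any set of at most $m$ items and any schedule of at most $m$ lookups:*

1. *the distribution of the view depends only on $m$ and the number of lookups;*
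2. *the table aborts with probability at most $N^{-3}$;*
3. *conditioned on a view without an abort and on the final set of occupied cells, the remaining items are assigned to those cells by a uniformly random bijection.*

*Proof.* (1) We prove the statement for every subtree, working up from the leaves. In a leaf, the order of the cells is uniform given that there is no tie. The lookups probe distinct entries of that order, so they form a uniformly random sequence of distinct cells.

For an inner vertex, condition on all the labels of its splitter. This fixes the items and the schedule of each child. By induction, the children's views are independent, and their distributions depend only on how many lookups each child receives. These numbers are determined by the splitter's view, to which Lemma 4.1 applies. The view of the subtree is a fixed function of the splitter's view and the children's views.

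(2) By Lemma 4.1, a level-$i$ splitter aborts with probability at most $A_i\exp(-s_{i+1}/(12h+3))$.

For the quotas, part (1) lets us assume that all lookups are dummies. A level-$i$ vertex then outputs a prefix of its sequence $Y$ of length at most $(1+i/h)s_i$. By the Chernoff bound, a given child exceeds its quota with probability at most $\exp(-s_{i+1}/(6h^2))$.

Both bounds are $N^{-\omega(1)}$. A leaf has a tie with probability at most $D^{O(1)}N^{-5}$. A union bound over the $O(N)$ vertices completes the proof.

(3) Permuting the names of the items that are never looked up preserves the distribution of the experiment. It changes neither the view nor the final set of occupied cells. ∎

### 5.2 Building a table from its layout

Suppose the items come in two classes, of hidden sizes $k_1$ and $k_2$. The *layout* of an ideal table consists of:

- at each inner vertex, the histograms of the labels $X_a$ of class 1, of class 2, and of no item;
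- at each leaf, the dummy list and the set of cells occupied by each class.

If the setup aborts, the layout records where. Let $S_1,S_2$ be the sets of all cells occupied by the two classes.

**Lemma 5.2.** *Given $k_1$ and $k_2$, a layout can be sampled in $O(\lambda^2m)$ steps, obliviously up to an abort. Suppose that the classes are then assigned to $S_1$ and $S_2$ by independent uniform bijections, and that every inner vertex runs the corrector. Then the placement of the items and the view have the same joint distribution as in the ideal table. All lookups together take $O(\lambda^2m)$ steps, and the probes are determined by the view.*

*Proof.* Work from the root down. At each inner vertex, draw the three histograms by Lemma 2.4. Their sum is $H^0$, and the first two give the class sizes of the children. At each leaf, draw the random order, tag its entries by class, and sort the tags back into cell order.

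Level $i$ has $m/s_i$ vertices. As $A_i^3\le s_i$, it costs $O(\lambda m+\lambda hm(\log A_i)/D)$ steps. Since $\sum_i\log A_i\le\log m\le D+1$, the inner levels cost $O(\lambda hm)$ in total. Leaves have $D^{O(1)}$ cells each, so sorting them costs $O(\lambda)$ per cell.

In the ideal table, renaming items within a class preserves the distribution and fixes the layout. So, given the layout, the two assignments are independent and uniform. The layout and placement therefore have their ideal joint distribution. Applying Lemma 4.3 to the vertices from the root down gives the claims about the view and the probes. It also bounds the cost of the lookups by $O(\lambda m)$ per level. ∎

## 6 The overhead of perfect security

### 6.1 Overview and discussion

We store the array in a binary trie. A request removes one root-to-leaf path and writes a new copy of it. The nodes of each depth are kept in tables that are merged as in a binary counter.

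By Lemma 5.1(3), the items left in a table are already uniformly shuffled. A merge therefore only has to sample a layout and move the items into it, by *any* rule that ignores their identities. We use this freedom to make the moves cheap to describe.

### 6.2 Serving requests

**Epochs.** An epoch starts from a *snapshot* of the array and an empty trie. It performs $N$ writes that load the snapshot, and then up to $N$ requests of the user. A *journal* records the address and resulting value of each completed request.

The epoch ends after these requests, or at the first abort. We then compute the next snapshot by obliviously sorting the old snapshot together with the journal and keeping the latest value of each address. This takes $O(ND)$ steps. An interrupted request is repeated in the next epoch, which uses fresh randomness.

**Nodes.** Number the requests of an epoch $t=0,1,\dots$, and let $a_t\in\{0,1\}^D$ be their addresses. For each depth $d\in\{1,\dots,D\}$, request $t$ creates a *node* $(t,d)$ for the prefix $a_t[1..d]$. The node is *live* until the next request with that prefix. So each prefix has at most one live node.

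A node stores $t$ and $a_t$. At depth $D$ it also stores the value. At smaller depths it stores pointers to the live nodes of its two child prefixes. A pointer is either null or consists of a creation time and a cell index. The two pointers of the root are kept in registers.

**Tables.** After $t$ requests, the binary expansion of $t$ partitions $\{0,\dots,t-1\}$ into dyadic intervals of decreasing lengths, which we call *active*. For each active interval $I$ and depth $d$, a table $\mathcal T(I,d)$ of size $|I|$ holds the live nodes of depth $d$ created during $I$.

All depths use identical copies of one address space of cells. Within an epoch, every table and scratch array gets new cells. We write $\mathrm{home}(t)$ for the single cell of $\mathcal T(\{t\},d)$.

> **Request $t$.** For $d=1,\dots,D$:
>
> 1. Take the pointer for $a_t[1..d]$ from the node retrieved at depth $d-1$, or from the root.
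> 2. Make one lookup in $\mathcal T(I,d)$ for every active $I$. It is real if the pointer's time lies in $I$, and a dummy otherwise. A null pointer yields a blank node.
> 3. Write a copy of the retrieved node to $\mathrm{home}(t)$, as node $(t,d)$. In the copy, redirect the pointer along $a_t$ to node $(t,d+1)$ or, if $d=D$, perform the read or write.
>
> Redirect the root pointer along $a_t$ to node $(t,1)$. Make $\{t\}$ active, and merge the last two active intervals as long as they have equal length.

An interval stays active for at most $|I|$ requests, so each table receives a valid schedule of at most $|I|$ lookups.

### 6.3 Merging (correcting the positions)

We first describe how items are moved.

**Lemma 6.1** (Short moves). *Let $P$ and $Q$ be arrays of $n\le N^{O(1)}$ cells with equally many marked cells, where the marked cells of $Q$ are empty. A deterministic oblivious procedure moves the marked records of $P$ to the marked cells of $Q$, and leaves the other cells of $Q$ unchanged. It uses $O(n)$ conditional swaps and $O(\lambda n)$ steps. Moreover:*

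1. *the resulting bijection depends only on the two sets of marked cells;*
2. *at most $4n/D$ records are flagged as* long*; every other record receives an $O(\lambda)$-bit* hint*, from which its new index can be computed in $O(\lambda)$ steps given its old index.*

*Proof.* Put a placeholder in each marked cell of $Q$, labelled by its index. Let $Z=2\Delta D$. If $n\le Z$, compact both arrays, swap the records with the placeholders, and undo the compaction of $Q$. The hint is the new index itself.

Otherwise, pad both arrays to length $BZ\le4n$, with $B$ a power of four. View them as $B$ blocks of $Z$ cells, and proceed as follows.

1. In both arrays, compact each block. Then move the contents of offset $i$ of block $b$ to offset $i$ of block $\sigma_{i\bmod\Delta}(b)$, by swaps into a new array. Compact each block again.
2. Wherever a record of $P$ and a placeholder now have the same index, swap them and unmark both.
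3. Compact both arrays globally. Swap the remaining records with the remaining placeholders, and flag these records as long.
4. Undo all swaps made within $Q$ and its scratch arrays.

Each record ends in the original cell of its placeholder. All decisions depend only on the marks, and the costs are as claimed.

Consider a record from block $b$ that is matched in step 2. If it used $\sigma_e$ and its placeholder used $\sigma_{e'}$, then it ends in block $\sigma_{e'}^{-1}(\sigma_e(b))$. Its hint consists of $e$, $e'$ and the final offset, which is $O(\log\Delta+\log Z)=O(\lambda)$ bits.

It remains to count the long records. Let $x,y\in[0,Z]^B$ count the marks per block in $P$ and $Q$ initially, and let $x',y'$ count them after step 1. Block $b$ of $P$ sends $x_b/\Delta\pm1$ marks along each $\sigma_e$. Hence $\|x'-Mx\|_\infty\le\Delta$, and likewise for $y$. The entries of $x-y$ sum to zero, so by Fact 2.3 the number of records left after step 2 is
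$$\tfrac12\|x'-y'\|_1\le\Delta B+\tfrac12\sqrt B\,\|M(x-y)\|_2\le\Delta B+\frac{BZ}{2D}=\frac{BZ}{D}\le\frac{4n}D.\qquad∎$$

> **Merging $I_1$ and $I_2$ into $I$.** For each depth $d$, count the items of $\mathcal T(I_1,d)$ and $\mathcal T(I_2,d)$. Sample a layout for $\mathcal T(I,d)$ with these as the two classes. Move them to $S_1$ and $S_2$ by two calls to Lemma 6.1, padding the source arrays as needed. When all depths are done, repair the pointers by Lemma 6.3 below.

Write $m=|I|$. The calls to Lemma 6.1 use the same sequence of cell pairs at every depth. We record each swap once, as a triple $(x,y,\mu)$. Here $x$ and $y$ are the cells, and bit $d$ of the word $\mu$ says whether they were exchanged at depth $d$.

The *history* of $I$ is the history of $I_1$, then that of $I_2$, then the $O(\lambda m)$ triples of this merge. A singleton has empty history. So the history of $I$ has length $O(\lambda mD)$.

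At the time of the merge, $I$ consists of the $m$ most recent requests. The parent of a live node is at least as recent as the node itself. Hence every pointer that needs repair lies in the root or in a node created during $I$.

**Lemma 6.2** (One bit to every parent). *Suppose every live node created during $I$ holds a bit. An oblivious procedure delivers each bit at depths $2,\dots,D$ to the node's parent. It takes $O(\lambda mD)$ steps for all depths together.*

*Proof.* At depth $d$, the history composes to a permutation $\rho_d$ of the cells. Lookups only erase nodes in place, so a live node $(t,d)$ is in cell $\rho_d(\mathrm{home}(t))$.

Give each cell $x$ that occurs in the history a scratch word $W[x]$. Its bit $d$ is the bit of the live depth-$d$ node in cell $x$, or zero if there is none. A triple $(x,y,\mu)$ can be applied to all $D$ bit positions in $O(1)$ steps: compute $z=(W[x]\oplus W[y])\wedge\mu$ and XOR $z$ into both words.

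*From cells to times.* Apply the history backwards. Now bit $d$ of $W_t=W[\mathrm{home}(t)]$ is the bit of node $(t,d)$ if that node is live, and zero otherwise.

*From children to parents.* For $c\in\{0,1\}$ and $t\in I$, define a word $U_c(t)$. Its bit $d$ is the OR of bit $d$ of $W_{t'}$ over all $t'\in I$ with
$$a_{t'}[1..d]=a_t[1..d-1]\,c.$$
A prefix has at most one live node. So this is the bit of the live node for the prefix $a_t[1..d-1]\,c$, whenever that node was created during $I$.

To compute $U_c$, sort the triples $(a_t,t,W_t)$ by address. Addresses with a common prefix are now consecutive. Scan from left to right with one running word. On reaching an address $a_t$ that shares exactly $j$ leading bits with its predecessor, clear the bits $d>j+1$. Then OR in those bits $d$ of $W_t$ for which $a_t[d]=c$, and store the result. This accounts for all $t'$ up to $t$ in the sorted order. A scan from right to left accounts for the others, and we OR the two results. Then sort back by time. This stage costs $O(mD)$ steps.

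*From times to cells.* For each $c$, shift $U_c(t)$ so that bit $d$ moves to position $d-1$, and store it in $W[\mathrm{home}(t)]$. Apply the history forwards. Each live node of depth $d-1$ now finds the bit of its child $c$ in position $d-1$ of its own cell's word.

Each replay costs $O(\lambda mD)$ steps. So do packing and unpacking the words, since there are $D$ tables of $O(\lambda m)$ cells. The cell pairs in the history are public, so the procedure is oblivious. ∎

**Lemma 6.3** (Repairing pointers). *After a merge, all pointers in the root and in live nodes can be corrected obliviously in $O(\lambda^2mD)$ steps.*

*Proof.* The root is repaired by scanning $\mathcal T(I,1)$.

For the other pointers, run Lemma 6.2 $O(\lambda)$ times, to send every hint and every long flag to the parent. A parent knows its child's creation time and old index. So, in one scan of the tables, it can repair each pointer into $I$ whose target is not long. This takes $O(\lambda)$ steps per cell.

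Long nodes are handled separately for each depth $d\ge2$ and each value $c$ of the last bit of their prefix. Let $n=O(\lambda m)$ be the number of cells in a table. Form two scratch arrays:

- one aligned with $\mathcal T(I,d)$, containing the creation time and new index of each such long node;
- one aligned with $\mathcal T(I,d-1)$, containing the creation time in each pointer to such a node.

The two arrays contain the same set of times, and at most $8n/D$ of them. Compact both, and sort their first $\lceil8n/D\rceil$ entries by time, with empty entries last. Copy the indices across, undo the swaps in the second array, and write the indices into the parents. This costs $O(n)$ steps for each $d$ and $c$. ∎

### 6.4 Analysis

By Lemma 6.3 and induction on time, all pointers are correct between requests. So every request is answered correctly. It remains to prove security and to add up the costs.

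**Lemma 6.4.** *The distribution of the trace of an epoch depends only on the number of requests available to it. The epoch aborts with probability at most $1/N$.*

*Proof.* Fix the requests. They determine the items, the two classes and the schedule of every table. The number of lookups in each schedule depends only on the number of requests.

For the analysis, let every table run until its schedule ends or it aborts, regardless of what other tables do. Real lookups use the true positions. If a table aborts, replace the table into which it would be merged by an independent ideal table with the prescribed items. These conventions change nothing up to the first abort.

We claim that the placement and view of $\mathcal T(I,d)$ are distributed as in the ideal table, independently of the views of all $\mathcal T(I',d)$ with $I'\subsetneq I$. We use induction on $|I|$. For singletons there is nothing to prove.

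Let $I=I_1\cup I_2$. Condition on the views of all these smaller tables, and on the final sets of occupied cells of $\mathcal T(I_1,d)$ and $\mathcal T(I_2,d)$. If either of these two tables aborted, the claim holds by convention.

Otherwise, the induction hypothesis and Lemma 5.1(3) show that the remaining items of each are uniformly assigned to its occupied cells. The two assignments are independent, because the tables under $I_1$ and those under $I_2$ use disjoint coins.

The new layout is drawn with fresh coins. Given the layout, Lemma 6.1(1) shows that each class is moved by a fixed bijection. So the classes are assigned to $S_1$ and $S_2$ independently and uniformly. By Lemma 5.2, the new table has the ideal distribution, whatever we conditioned on. This proves the claim.

Disjoint intervals and different depths use disjoint coins. Together with the claim, this shows that the views of all tables are mutually independent. By Lemma 5.1(1), their joint distribution depends only on the number of requests.

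The probes made inside a table are determined by its view, and all other probes are oblivious. So the trace up to the first abort is a fixed function of the views.

There are at most $4ND$ tables. By Lemma 5.1(2), the probability of an abort is at most $4ND\cdot N^{-3}\le1/N$. ∎

*Proof of Theorem 1.1.* The trace of an epoch shows how many requests it completed, and each epoch uses fresh coins. Applying Lemma 6.4 to successive epochs therefore gives perfect security.

Consider an interval of length $m$. By Lemmas 5.2 and 6.1, building its $D$ tables and serving all their lookups takes $O(\lambda^2mD)$ steps. Lemma 6.3 gives the same bound for the pointers. An epoch has at most $2N/m$ intervals of length $m$, for each of $D+2$ values of $m$. So every epoch takes $O(ND^2\lambda^2)$ steps, which also bounds its memory. Memory is reused between epochs.

Whatever happened earlier, an epoch finishes without an abort with probability at least $1-1/N$. It then completes $N$ user requests, or all that remain. The expected number of epochs is thus at most $2\lceil T/N\rceil$, and the expected number of steps is $O(TD^2\lambda^2)$. ∎

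## A Omitted proofs

*Proof of Lemma 2.4.* Start with the single count $k$. In each of $\log A$ rounds, split every count $\kappa$ into an independent $\mathrm{Bin}(\kappa,\frac12)$ variable and the remainder. This exposes the labels one bit at a time, so the final counts have the required distribution. We must implement a round without revealing the counts.

Let $c=\lceil n/A\rceil$. For a hidden $r\le c$, we can sample $\mathrm{Bin}(r,\frac12)$ by drawing $\lceil c/D\rceil$ random $D$-bit words, masking all but the first $r$ bits, and counting ones. Counting takes $O(\lambda)$ steps per word.

In each round, first draw a stock of $A$ independent $\mathrm{Bin}(c,\frac12)$ variables. Write each count as $\kappa=qc+r$ with $0\le r<c$. Add up the next $q$ unused variables of the stock, by scanning the whole stock, and add a fresh $\mathrm{Bin}(r,\frac12)$ variable.

The counts sum to at most $n$, so the quotients $q$ sum to at most $A$ and the stock suffices. Different counts use disjoint variables, so the results are independent binomials. A round takes $O(A^2+\lambda A(1+c/D))=O(\lambda(A^2+n/D))$ steps, and summing over the rounds gives the bound. ∎
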